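\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=(\roman*), font=\normalfont}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem*{problem}{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\cat}{{}^\frown}
\newcommand{\df}[1]{\emph{#1}}
\DeclareMathOperator{\cl}{cl}

\title{Group laws and Borel equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
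We show that Borel reducibility detects group laws. To every countable group $\Gamma$ we attach a Borel equivalence relation that is classifiable by a Polish group from a given variety exactly when $\Gamma$ belongs to that variety. The relation is induced by a free action of a closed subgroup of a product of countable groups. It follows that Polish groups with a two-sided invariant metric classify strictly more than abelian Polish groups, and that nilpotent groups of class two already do. The obstruction is read off from the closures of local orbits. As a further application, we find an action of a group with an invariant metric whose orbits cannot be classified by any solvable Polish group.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Since the work of Friedman and Stanley~\cite{FS89}, classification problems have been compared by means of Borel reductions, with the orbits of Polish group actions serving as the standard supply of invariants. An equivalence relation is said to be \df{classifiable by} a Polish group $H$ if it is Borel reducible to the orbit equivalence relation of a continuous action of $H$ on a Polish space. (Allowing Borel actions gives the same notion \cite[Theorem~5.2.1]{BK96}.) A recurring theme is to find out which properties of $H$ limit what it can classify. For topological properties, a good deal is known. Compact groups classify only smooth relations, and this characterizes them \cite{Sol00}. Locally compact groups classify only essentially countable ones \cite{Kec92}; see \cite{KMPZ} for partial converses. Turbulence \cite{Hjo00} is an obstruction to classification by non-archimedean groups. There are also obstructions for groups with a complete left-invariant metric \cite{Hjo99, LP18} and for \df{TSI} groups, those with a compatible two-sided invariant metric \cite{AP21}.

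The effect of algebraic hypotheses, such as commutativity, nilpotency or solvability, was considered by Hjorth~\cite{Hjo99} and is much less understood. Some solvable groups are known to be stronger than all abelian ones, but the reason is topological: abelian groups are TSI, while certain wreath products have actions that no TSI group can classify \cite{AP21}. Such arguments say nothing about the following basic question.

\begin{problem}
Is every equivalence relation that is classifiable by a TSI Polish group also classifiable by an abelian Polish group?
\end{problem}

The natural candidates for a counterexample were the non-hyperfinite countable Borel equivalence relations. They are induced by countable groups, which are TSI, and they are not classifiable by abelian groups that are countable (Gao and Jackson~\cite{GJ15}) or non-archimedean (Ding and Gao~\cite{DG17}). Hjorth asked whether this remains true for all abelian Polish groups. Allison~\cite{All23} showed that it does not, as every treeable countable Borel equivalence relation is classifiable by $\ell_1$, and Frisch and Shinko have announced that every countable Borel equivalence relation is classifiable by an abelian Polish group. To our knowledge, the problem itself has remained open.

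We give a negative answer and show, more generally, that every law of the classifying group is visible in the Borel reducibility hierarchy. A group word $w$ is a \df{law} of $H$ if $w(\bar h) = 1$ for all tuples $\bar h$ from $H$, and a \df{variety} is the class of all groups satisfying a given set of laws. A Polish group is \df{pro-countable} if its open normal subgroups form a neighborhood basis at the identity. Such groups are TSI and non-archimedean. Our main result reads as follows.

\begin{theorem}
\label{th:intro:main}
For every countable group $\Gamma$, there is a Borel equivalence relation $E_\Gamma$, induced by a free continuous action of a pro-countable Polish group, such that for every variety $\fV$, the following are equivalent:
\begin{enumerate}
\item $\Gamma \in \fV$;
\item $E_\Gamma$ is classifiable by a Polish group in $\fV$;
\item there is a Baire measurable reduction of $E_\Gamma$ to the orbit equivalence relation of a continuous action of a Polish group in $\fV$.
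\end{enumerate}
\end{theorem}

No assumption is made on the topology of the classifying group or on the stabilizers of its action. The theorem therefore determines completely how varieties compare in classification strength.

\begin{cor}
\label{c:intro:varieties}
\leavevmode
\begin{enumerate}
\item Let $\fU$ and $\fV$ be varieties. Then $\fU \sub \fV$ if and only if every equivalence relation classifiable by a Polish group in $\fU$ is classifiable by a Polish group in $\fV$.
\item Some pro-countable nilpotent group of class $2$ induces a Borel orbit equivalence relation that is not classifiable by any abelian Polish group.
\item Some pro-countable group induces a Borel orbit equivalence relation that is not classifiable by any Polish group satisfying a non-trivial law, and in particular not by any solvable one.
\end{enumerate}
\end{cor}

For instance, each increase in the nilpotency class or in the derived length yields new equivalence relations. If one only wants to defeat TSI groups, and in particular abelian ones, a very simple relation suffices. For $x, y \in \Gamma^{\N \times \N}$, put $x \mathrel{F_\Gamma} y$ if there is an eventually constant sequence $(\gamma_n)_n$ in $\Gamma$ such that for every $n$,
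\begin{equation*}
y(n, k) = \gamma_n\, x(n, k) \quad \text{for all but finitely many } k.
\end{equation*}

\begin{theorem}
\label{th:intro:tsi}
Let $\Gamma$ be a countable group and let $\fV$ be a variety. Then $F_\Gamma$ is induced by a free continuous action of a pro-countable Polish group, and it is classifiable by a TSI Polish group in $\fV$ if and only if $\Gamma \in \fV$.
\end{theorem}

Thus $F_\Gamma$ answers the problem above for every non-abelian $\Gamma$, for example the symmetric group on three letters.

Our approach has a parallel in the method of Hallb\"ack, Malicki, and Tsankov~\cite{HMT}. To prove essential countability for classes of locally compact metric structures, they take the types that can be joined to a given one by a chain of small steps within an open set, and use the closure of this class in the logic topology as an invariant. Local compactness guarantees that the closure of a small class is still small. We study analogous closures when this fails. For a pro-countable group acting by translations, the chain classes are cosets of open subgroups, and the closure of one class may contain many other classes from the same orbit. These are permuted by a countable group, and we show that the laws of any classifying group constrain this group. To deal with classifying groups that are not TSI, we iterate the closure operation as many times as the law has letters. The resulting criterion is Theorem~\ref{th:criterion}.

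We draw on several earlier works. The iterated closures are a version of Solecki's canonical approximations of a Polishable subgroup \cite{Sol99, FaS06}. Our examples are non-commutative relatives of the Polishable subgroups of high Borel rank constructed by Hjorth~\cite{Hjo06} and Lupini~\cite{Lup22}. The main lemma builds the trajectory of a point under a word one letter at a time, in the manner of Ab\'ert's proof~\cite{Abe05} that certain permutation groups satisfy no law.

In Section~\ref{sec:closures}, we define the iterated closures and show that abelian groups suffice for classification when the closures are small. Section~\ref{sec:lifts} contains the Baire category arguments. The criterion is proved in Section~\ref{sec:general} and sharpened for TSI groups in Section~\ref{sec:tsi}. In Section~\ref{sec:trees}, we construct the examples and deduce the results stated above.


\section{Closures of local orbits}
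\label{sec:closures}

\subsection{Iterated closures}

Until the end of Section~\ref{sec:tsi}, we fix a Polish group $X$ and a subgroup $G \leq X$ that carries a pro-countable Polish group topology for which the inclusion $G \to X$ is continuous. For subsets of $G$, the words ``open'' and ``dense'' refer to this Polish topology, while a bar always denotes closure in $X$. We let $\cN$ be the set of open normal subgroups of $G$. They have countable index in $G$, and they are Borel subsets of $X$ by the Lusin--Souslin theorem. The action of $G$ on $X$ by left translation is free and continuous. Its orbit equivalence relation
\begin{equation*}
x \mathrel{E^X_G} y \iff yx^{-1} \in G
\end{equation*}
is Borel.

Let $U$ be an open neighborhood of $x \in X$ and let $K \in \cN$. The \df{local orbit} of $x$ consists of the points that can be reached from $x$ by finitely many steps from $K$ without leaving $U$. This is the counterpart in our setting of the chain classes of \cite[Section~6]{HMT}. When $K$ is small enough, the local orbit is just $Kx$, and its closure meets the orbit of $x$ in $(G \cap \overline{K})x$. This leads to the following definition.

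\begin{defn}
\label{df:closures}
For $K \in \cN$ and $m \in \N$, define $\cl_m(K) \sub G$ recursively by
\begin{equation*}
\cl_0(K) = G \cap \overline{K}, \qquad \cl_{m+1}(K) = \bigcap_{N \in \cN} K \cl_m(N).
\end{equation*}
\end{defn}

In other words, $\cl_{m+1}(K)$ is the closure of $K$ in the group topology that has the sets $\cl_m(N)$ as basic neighborhoods of the identity.

\begin{lemma}
\label{l:closures}
Let $K, N \in \cN$ and $m \in \N$.
\begin{enumerate}
\item \label{i:cl:1} We have $\cl_m(K) \in \cN$ and $K \sub \cl_{m+1}(K) \sub \cl_m(K)$. If $N \sub K$, then $\cl_m(N) \sub \cl_m(K)$.
\item \label{i:cl:2} Every neighborhood of $1$ in $X$ contains $\cl_0(K')$ for some $K' \in \cN$.
\item \label{i:cl:3} If $\Lambda$ is a dense subgroup of $G$ and $g \in \cl_{m+1}(K)$, then there is $k \in \Lambda \cap K$ with $kg \in \cl_m(N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\ref{i:cl:1} The set $\overline{K}$ is a subgroup of $X$ normalized by $G$, and products and intersections of normal subgroups are normal subgroups. So $\cl_m(K)$ is a normal subgroup of $G$. It contains $K$, hence it is open. Taking $N = K$ in the definition gives $\cl_{m+1}(K) \sub \cl_m(K)$. Monotonicity in $K$ is immediate.

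\ref{i:cl:2} By continuity of the inclusion, every closed neighborhood of $1$ in $X$ contains some $K' \in \cN$.

\ref{i:cl:3} The set of $k \in K$ with $kg \in \cl_m(N)$ is non-empty by definition and open by \ref{i:cl:1}, so it meets $\Lambda$.
\end{proof}

\subsection{The case of small closures}

If $G$ is locally compact, then all sufficiently small $K \in \cN$ are compact and satisfy $\cl_0(K) = K$. The next proposition shows that in this and similar situations, the algebraic structure of $G$ is no obstacle to classification by abelian groups. It is not needed for the main results, but it explains where counterexamples have to be sought. The second half of its proof establishes the result of Allison and of Frisch and Shinko mentioned in the introduction, and we include it only for completeness.

\begin{prop}
\label{p:small-closures}
Suppose that the groups $\cl_0(K)$, for $K \in \cN$, form a neighborhood basis at $1$ in $G$. Then $E^X_G$ is classifiable by an abelian Polish group.
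\end{prop}
\begin{proof}
Choose a decreasing neighborhood basis $(K_n)_n$ in $\cN$ with $\cl_0(K_n) = K_n$. The countable group $G/K_n$ acts on the Polish space of right cosets of $\overline{K_n}$ by $g \cdot \overline{K_n}x = \overline{K_n}gx$. Let $R_n$ be the orbit equivalence relation of this action. We claim that $x \mapsto (\overline{K_n}x)_n$ reduces $E^X_G$ to $\prod_n R_n$. It clearly preserves equivalence. Conversely, suppose that $yx^{-1} \in \overline{K_n}g_n$ with $g_n \in G$ for all $n$. Then $g_{n+1}g_n^{-1} \in G \cap \overline{K_n} = K_n$, so $(g_n)_n$ converges in $G$ to some $g \in \bigcap_n K_ng_n$. Hence $yx^{-1}g^{-1} \in \bigcap_n \overline{K_n} = \{1\}$.

By taking product actions, it now suffices to show that any countable Borel equivalence relation $R$ on a standard Borel space $S$ is classifiable by $A = c_0(\N \times \N)$. Let $R$ be induced by a Borel action of a countable group. An integer-valued length function with finite balls on this group induces a Borel metric $\delta$ on the $R$-classes whose balls of each radius have bounded size. By \cite{KST99}, for $n \geq 1$ there is a Borel map $\chi_n \colon S \to \N$ such that $\chi_n(x) \neq \chi_n(y)$ whenever $0 < \delta(x, y) \leq 2n$. Put
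\begin{equation*}
\phi_{n,i}(x) = \max\big(0,\, 1 - \delta(x, \chi_n^{-1}(i))/n\big), \qquad \phi_{0,i} = 0,
\end{equation*}
and for $x \mathrel{R} y$, let $c(x, y) = (\phi_{n,i}(y) - \phi_{n,i}(x))_{n,i}$. The $n$-th row of $c(x, y)$ has finite support and is bounded by $\delta(x, y)/n$, so $c(x, y) \in A$. If $\delta(x, y) = n \geq 1$, then the entry of $c(x, y)$ at $(n, \chi_n(x))$ is $-1$. Consider the countable Borel equivalence relation on $S \times A$ that identifies $(x, a)$ with $(y, a + c(x, y))$ for $y \mathrel{R} x$. The second coordinates of distinct points of a class are at distance at least $1$, so this relation has a Borel transversal. Its quotient is thus a standard Borel space on which $A$ acts in a Borel way by translation, and sending $x$ to the class of $(x, 0)$ is the required reduction.
\end{proof}


\section{Lifts along a reduction}
\label{sec:lifts}

In this section and the next two, $H$ is a Polish group acting continuously on a Polish space $Y$, and $f \colon X \to Y$ is a Baire measurable reduction of $E^X_G$ to the orbit equivalence relation of this action. We fix a countable dense subgroup $\Lambda \leq G$ and a compatible left-invariant metric $d$ on $H$. We write $|h| = d(h, 1)$ and $B_\eps = \{h \in H : |h| < \eps\}$. Note that $|h^{-1}| = |h|$ and $|hh'| \leq |h| + |h'|$.

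For $z, z' \in X$, the set of \df{lifts} from $z$ to $z'$ is
\begin{equation*}
L(z, z') = \{h \in H : h \cdot f(z) = f(z')\}.
\end{equation*}
It is non-empty exactly when $z' \in Gz$, and we have
\begin{equation*}
L(z', z) = L(z, z')^{-1}, \qquad L(z', z'')\, L(z, z') \sub L(z, z'').
\end{equation*}
We will use the orbit continuity lemma of Hjorth~\cite{Hjo00} in the following form.

\begin{lemma}[{\cite[Lemma~2.5]{LP18}}]
\label{l:orbit-continuity}
There is a dense $G_\delta$ set $C_0 \sub X$ on which $f$ is continuous and which has the following property. For every $x \in C_0$ and every open neighborhood $W$ of $1$ in $H$, there are open neighborhoods $U$ of $x$ in $X$ and $V$ of $1$ in $G$ such that for every $z \in U \cap C_0$, we have $f(gz) \in W \cdot f(z)$ for comeagerly many $g \in V$.
\end{lemma}

\begin{lemma}
\label{l:generic-set}
There is a $\Lambda$-invariant dense $G_\delta$ set $C \sub X$ such that:
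\begin{enumerate}
\item \label{i:C:1} $f|_C$ is continuous;
\item \label{i:C:2} for every $g \in \Lambda$ and every open $O \sub H$, the set $\{z \in C : L(gz, z) \cap O \neq \emptyset\}$ is open in $C$;
\item \label{i:C:3} for every $x \in C$ and every neighborhood $W$ of $1$ in $H$, there is $K \in \cN$ such that
\begin{equation}
\label{eq:small}
L(z, kz) \cap W \neq \emptyset \quad \text{for all } z \in C \cap \cl_0(K)x \text{ and all } k \in \Lambda \cap K.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C_1 = \bigcap_{g \in \Lambda} gC_0$. For $g \in \Lambda$ and $O$ in a countable basis of $H$, the set $\{z \in C_1 : L(gz, z) \cap O \neq \emptyset\}$ is analytic, so it differs from an open set by a meager set. Let $C_2 \sub C_1$ be a dense $G_\delta$ set avoiding these countably many meager sets, and put $C = \bigcap_{g \in \Lambda} gC_2$. Then \ref{i:C:1} and \ref{i:C:2} hold.

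For \ref{i:C:3}, choose an open $W_0 \ni 1$ with $W_0^{-1}W_0 \sub W$, and let $U$ and $V$ be given by Lemma~\ref{l:orbit-continuity} for $x$ and $W_0$. By Lemma~\ref{l:closures}, there is $K \in \cN$ with $K \sub V$ and $\cl_0(K)x \sub U$. If $z$ and $k$ are as in \eqref{eq:small}, then $z$ and $kz$ both lie in $U \cap C_0$. So for comeagerly many $g \in K$, the point $f(gz) = f((gk^{-1})kz)$ belongs to both $W_0 \cdot f(z)$ and $W_0 \cdot f(kz)$. It follows that $f(kz) \in W_0^{-1}W_0 \cdot f(z)$.
\end{proof}

We fix such a set $C$. When \eqref{eq:small} holds, we say that $K$ is \df{$W$-small at $x$}. This property passes to smaller members of $\cN$. The next lemma is the only place where we use that $f$ is a reduction and not merely a homomorphism.

\begin{lemma}
\label{l:small-lifts}
Let $(v_n)_n$ be a sequence in $\Lambda$ that converges to $1$ in $X$. If $d(1, L(z, v_nz)) \to 0$ for every $z \in C$, then $v_n \to 1$ in $G$.
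\end{lemma}
\begin{proof}
Otherwise, after passing to a subsequence, there is $N \in \cN$ with $v_n \notin N$ for all $n$. Fix $x \in C$ and complete compatible metrics $\rho_C$ on $C$ and $\rho_H$ on $H$. We define integers $n_i$ and, for $\sigma \in 2^{<\N}$, elements $u_\sigma \in \Lambda$ and $a_\sigma \in L(x, u_\sigma x)$. Start with $u_\emptyset = 1$ and $a_\emptyset = 1$. Suppose that $u_\sigma$ and $a_\sigma$ are defined for all $\sigma$ of length $i$. Applying the hypotheses to the finitely many points $u_\sigma x \in C$, we find $n_i$ and $t_\sigma \in L(u_\sigma x, v_{n_i}u_\sigma x)$ such that for all these $\sigma$,
\begin{equation*}
\rho_C(v_{n_i}u_\sigma x, u_\sigma x) < 2^{-i} \quad \text{and} \quad \rho_H(t_\sigma a_\sigma, a_\sigma) < 2^{-i}.
\end{equation*}
Put $u_{\sigma 0} = u_\sigma$, $a_{\sigma 0} = a_\sigma$, $u_{\sigma 1} = v_{n_i}u_\sigma$, and $a_{\sigma 1} = t_\sigma a_\sigma$.

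For $\alpha \in 2^\N$, the limits $u_\alpha = \lim_i u_{\alpha|i}$ in $X$ and $a_\alpha = \lim_i a_{\alpha|i}$ in $H$ exist, $u_\alpha x \in C$, and the map $\alpha \mapsto u_\alpha$ is continuous from $2^\N$ to $X$. By continuity of $f|_C$, we have $a_\alpha \cdot f(x) = f(u_\alpha x)$. As $f$ is a reduction, $u_\alpha \in G$.

The countably many cosets of $N$ in $G$ are Borel in $X$. Hence for one of them, the set of $\alpha$ such that $u_\alpha$ lies in it is comeager in the cylinder determined by some $\sigma \in 2^{<\N}$. Thus there is $\beta \in 2^\N$ with $u_{\sigma 0 \beta}^{-1}u_{\sigma 1 \beta} \in N$. On the other hand, if $i$ is the length of $\sigma$, the construction gives
\begin{equation*}
u_{\sigma 0 \beta}^{-1}u_{\sigma 1 \beta} = u_\sigma^{-1}v_{n_i}u_\sigma,
\end{equation*}
which does not belong to the normal subgroup $N$. This is a contradiction.
\end{proof}


\section{Laws of the classifying group: the general case}
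\label{sec:general}

We now come to the criterion. It says that a law of $H$, viewed as a map $G^r \to G$, is continuous at the identity even if its domain is given the coarser topology defined by the iterated closures.

\begin{theorem}
\label{th:criterion}
Suppose that $E^X_G$ has a Baire measurable reduction to the orbit equivalence relation of a continuous action of a Polish group $H$. Let $w$ be a law of $H$ of length $\ell \geq 1$ in $r$ variables. Then for every $N \in \cN$, there is $K \in \cN$ such that
\begin{equation*}
w(g_1, \ldots, g_r) \in N \quad \text{for all } g_1, \ldots, g_r \in \cl_\ell(K).
\end{equation*}
\end{theorem}

A lift for $w(\bar g)$ can be obtained by multiplying lifts for its letters. The difficulty is that different occurrences of $g_j$ are applied at different points of $X$, so their lifts are unrelated and the law cannot be used. We will instead keep a single lift $h_j$ for each variable and follow the trajectory of a point of $(H, d)$ under $w(\bar h)$. After each letter, we move the endpoints of all the lifts closer together while barely disturbing the part of the trajectory already built. Each such adjustment uses up one level of the iterated closure.

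\begin{lemma}
\label{l:main}
Let $w$ be as in Theorem~\ref{th:criterion}, let $x \in C$ and $\eps > 0$, and let $K \in \cN$ be $B_\eps$-small at $x$. Then for all $g_1, \ldots, g_r \in \Lambda \cap \cl_\ell(K)$,
\begin{equation*}
d\big(1, L(x, w(\bar g)^{-1}x)\big) < (2\ell^2 + \ell + 3)\eps.
\end{equation*}
\end{lemma}
\begin{proof}
Let $Z = (\Lambda \cap \cl_0(K))x$. This is a subset of $C$ that is invariant under $\Lambda \cap K$ and under each $g_j^{\pm 1}$. By the choice of $K$,
\begin{equation}
\label{eq:K-moves}
L(z, z') \cap B_\eps \neq \emptyset \quad \text{whenever } z, z' \in Z \text{ and } z' \in Kz.
\end{equation}
Write $w = \xi_{j_\ell}^{e_\ell} \cdots \xi_{j_1}^{e_1}$, where $\xi_1, \ldots, \xi_r$ are the variables and $e_i = \pm 1$. Put $p_0 = 1$ and $p_i = g_{j_i}^{e_i}p_{i-1}$, so that $p_\ell = w(\bar g)$.

For $i = 0, \ldots, \ell$, we construct $b_i \in H$, $z_i \in Z$, and $K_i \in \cN$ with $K_i \sub K$. Along the way, we maintain triples $(x_j, y_j, h_j) \in Z \times Z \times H$, for $1 \leq j \leq r$, which are modified from one stage to the next. Let
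\begin{equation*}
W_i = \{t \in H : d(tb_a, b_a) < \eps \text{ for all } a \leq i\}.
\end{equation*}
This is a symmetric open neighborhood of $1$. At stage $i$, we require:
\begin{enumerate}[label=(\alph*)]
\item \label{i:a} $x_j \in Kx$, $y_j \in Kg_jx$, and $h_j \in L(x_j, y_j)$ for all $j$;
\item \label{i:b} $x_j, y_j \in \cl_{\ell - i}(K_i)z_i$ for all $j$;
\item \label{i:c} $K_i$ is $W_i$-small at $z_i$;
\item \label{i:d} $d\big(b_i, L(p_i^{-1}z, z)\big) < (i+1)\eps$ for all $z \in C \cap \cl_0(K_i)z_i$;
\item \label{i:e} $d(h_{j_a}^{e_a}b_{a-1}, b_a) \leq 2i\eps$ for $1 \leq a \leq i$.
\end{enumerate}
At stage $0$, take $b_0 = 1$, $z_0 = x$, $K_0 = K$, $x_j = x$, $y_j = g_jx$, and any $h_j \in L(x, g_jx)$. Conditions \ref{i:a}--\ref{i:c} hold by hypothesis, \ref{i:d} holds because $1 \in L(z, z)$, and \ref{i:e} is vacuous.

Suppose that stage $i < \ell$ is complete, and let $j = j_{i+1}$ and $e = e_{i+1}$. Put $(s, s') = (x_j, y_j)$ if $e = 1$ and $(s, s') = (y_j, x_j)$ if $e = -1$. By \ref{i:a} and the normality of $K$, in both cases $h_j^e \in L(s, s')$ and $s' \in Kg_j^es$. Define
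\begin{equation*}
b_{i+1} = h_j^eb_i, \qquad z_{i+1} = s'.
\end{equation*}

We first choose $K_{i+1}$. By \ref{i:b} and \ref{i:d}, there is $b \in L(p_i^{-1}s, s)$ with $d(b_i, b) < (i+1)\eps$. As $p_{i+1}^{-1}s' = p_i^{-1}g_j^{-e}s' \in Kp_i^{-1}s$, we obtain from \eqref{eq:K-moves} some $t \in L(p_{i+1}^{-1}s', p_i^{-1}s)$ with $|t| < \eps$. Then $h_j^ebt \in L(p_{i+1}^{-1}s', s')$, and by left invariance,
\begin{equation*}
d(b_{i+1}, h_j^ebt) = d(b_i, bt) \leq d(b_i, b) + |t| < (i+2)\eps.
\end{equation*}
So the inequality in \ref{i:d} for $i+1$ holds at $z = z_{i+1}$. By Lemma~\ref{l:generic-set}~\ref{i:C:2}, it holds on a neighborhood of $z_{i+1}$ in $C$. By Lemma~\ref{l:closures}~\ref{i:cl:2} and Lemma~\ref{l:generic-set}~\ref{i:C:3}, we can now choose $K_{i+1} \sub K$ in $\cN$ so that \ref{i:c} and \ref{i:d} hold for $i+1$.

Next we modify the triples. Consider the list of endpoints $x_1, y_1, \ldots, x_r, y_r$. The entry that we called $s'$ is left unchanged. If $q$ is any other entry, then $qz_{i+1}^{-1} \in \cl_{\ell - i}(K_i)$ by \ref{i:b}, so Lemma~\ref{l:closures}~\ref{i:cl:3} gives $k \in \Lambda \cap K_i$ with
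\begin{equation*}
kq \in \cl_{\ell - i - 1}(K_{i+1})z_{i+1}.
\end{equation*}
By \ref{i:b} and \ref{i:c} for $i$, there is $t_q \in L(q, kq) \cap W_i$. Replace $q$ by $kq$. At the same time, replace $h_{j'}$ by $h_{j'}t_q^{-1}$ if $q$ is the entry $x_{j'}$, and by $t_qh_{j'}$ if $q$ is the entry $y_{j'}$. Once this is done for all entries, \ref{i:a} and \ref{i:b} hold for $i+1$.

It remains to check \ref{i:e}. Each $h_{j'}^{\pm 1}$ has been multiplied on each side by at most one element of $W_i$, and elements of $W_i$ are isometries of $(H, d)$ that move $b_0, \ldots, b_i$ by less than $\eps$. So for $a \leq i$, the distance in \ref{i:e} has grown by at most $2\eps$. For $a = i+1$, recall that the entry $s'$ was not changed. Hence $h_j^e$ has been replaced by $h_j^et_s^{-1}$, and
\begin{equation*}
d(h_j^et_s^{-1}b_i, b_{i+1}) = d(t_s^{-1}b_i, b_i) < \eps.
\end{equation*}
This completes stage $i+1$.

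Now consider the triples at stage $\ell$. By \ref{i:e}, left invariance, and induction on $a$, we have $d(h_{j_a}^{e_a} \cdots h_{j_1}^{e_1}, b_a) \leq 2a\ell\eps$. Since $w(\bar h) = 1$, this yields $|b_\ell| \leq 2\ell^2\eps$. By \ref{i:b}, we may take $z = x_1$ in \ref{i:d}, and we obtain $b \in L(p_\ell^{-1}x_1, x_1)$ with $|b| < (2\ell^2 + \ell + 1)\eps$. Finally, $x_1 \in Kx$ and $p_\ell^{-1}x_1 \in Kp_\ell^{-1}x$, so by \eqref{eq:K-moves} there are $t, t' \in B_\eps$ with $t \in L(x, x_1)$ and $t' \in L(p_\ell^{-1}x_1, p_\ell^{-1}x)$. Then $t'b^{-1}t \in L(x, p_\ell^{-1}x)$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:criterion}]
Suppose that the conclusion fails for $N$, and let $(K_n)_n$ be a decreasing neighborhood basis at $1$ consisting of members of $\cN$. For each $n$, the set of $\bar g \in \cl_\ell(K_n)^r$ with $w(\bar g) \notin N$ is open in $G^r$ and non-empty, so it contains some $\bar g_n \in \Lambda^r$. Put $v_n = w(\bar g_n)^{-1}$. Then $v_n \in \Lambda \cap \cl_0(K_n)$, so $v_n \to 1$ in $X$. Given $z \in C$ and $\eps > 0$, the group $K_n$ is $B_\eps$-small at $z$ for all large $n$. Therefore Lemma~\ref{l:main} implies that $d(1, L(z, v_nz)) \to 0$. By Lemma~\ref{l:small-lifts}, $v_n \to 1$ in $G$, which contradicts $v_n \notin N$.
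\end{proof}


\section{Laws of the classifying group: invariant metrics}
\label{sec:tsi}

When $H$ has an invariant metric, errors can be moved freely through a product and a single closure is enough, whatever the length of the law.

\begin{theorem}
\label{th:criterion-tsi}
In the situation of Theorem~\ref{th:criterion}, suppose in addition that $H$ is TSI. Then for every $N \in \cN$, there is $K \in \cN$ such that
\begin{equation*}
w(g_1, \ldots, g_r) \in N \quad \text{for all } g_1, \ldots, g_r \in \cl_0(K).
\end{equation*}
\end{theorem}
\begin{proof}
Take $d$ to be two-sided invariant. Let $x \in C$, let $K \in \cN$ be $B_\eps$-small at $x$, and let $g_1, \ldots, g_r \in \Lambda \cap \cl_0(K)$. We will show that
\begin{equation}
\label{eq:tsi}
d\big(1, L(x, w(\bar g)^{-1}x)\big) < 3\ell\eps.
\end{equation}
The proof of Theorem~\ref{th:criterion} then applies, with $\cl_0$ in place of $\cl_\ell$ and \eqref{eq:tsi} in place of Lemma~\ref{l:main}.

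As before, let $Z = (\Lambda \cap \cl_0(K))x$, so that \eqref{eq:K-moves} holds. Choose $h_j \in L(x, g_jx)$. We claim that for every $z \in Z$, the set $L(z, g_jz)$ has an element at distance less than $3\eps$ from $h_j$. Indeed, $x \in \overline{K}z$ and $\Lambda \cap K$ is dense in $K$, so $x$ is in the closure of $(\Lambda \cap K)z$. By Lemma~\ref{l:generic-set}~\ref{i:C:2}, there are $z' \in (\Lambda \cap K)z$ and $h \in L(z', g_jz')$ with $d(h, h_j) < \eps$. By \eqref{eq:K-moves}, there are $t \in L(z, z')$ and $t' \in L(g_jz', g_jz)$ in $B_\eps$. Then $t'ht$ proves the claim.

Applying the claim at $g_j^{-1}z$ and taking inverses, we see that $L(z, g_j^{-1}z)$ likewise has an element at distance less than $3\eps$ from $h_j^{-1}$. Multiplying such lifts along the word $w^{-1}$ gives an element of $L(x, w(\bar g)^{-1}x)$ at distance less than $3\ell\eps$ from $w(\bar h)^{-1} = 1$.
\end{proof}


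\section{Labeled trees and classification by abelian groups}
\label{sec:trees}

To apply the two criteria, we need groups whose iterated closures contain copies of a prescribed countable group $\Gamma$. We obtain them from labelings of well-founded trees.

Let $T \sub \N^{<\N}$ be a well-founded tree whose root is not terminal and in which every non-terminal node $s$ has all the $s \cat n$, for $n \in \N$, as children. The \df{height} of a node is its least distance to a terminal node extending it. Let $X_T$ be the group of all functions from the terminal nodes of $T$ to $\Gamma$, with the product topology, and let
\begin{multline*}
G_T = \{g \in \Gamma^T : \text{for every non-terminal } s, \\
g(s \cat n) = g(s) \text{ for all but finitely many } n\}.
\end{multline*}
As a subgroup of $\Gamma^T$, the group $G_T$ satisfies every law of $\Gamma$. By well-foundedness, an element of $G_T$ is determined by its values at the terminal nodes, and we use this to regard $G_T$ as a subgroup of $X_T$.

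Let $D$ be the countable discrete group of eventually constant sequences in $\Gamma$. Recording the sequence $(g(s \cat n))_n$ for each non-terminal $s$ identifies $G_T$ with a subgroup of a countable power of $D$. This subgroup is closed, since it is defined by the conditions that for non-terminal $s \cat n$, the limit of the sequence at $s \cat n$ equals the $n$-th term of the sequence at $s$. So $G_T$ is a pro-countable Polish group, with a neighborhood basis at $1$ given by the open normal subgroups
\begin{equation*}
K_F = \{g \in G_T : g(s \cat n) = 1 \text{ for all } s \in F \text{ and } n \in \N\},
\end{equation*}
where $F$ ranges over finite sets of non-terminal nodes. The inclusion $G_T \to X_T$ is continuous, and we are in the setting of Section~\ref{sec:closures}.

For $\gamma \in \Gamma$ and $t \in T$, let $\gamma[t] \in G_T$ be the labeling that equals $\gamma$ at $t$ and all its extensions, and $1$ elsewhere. We say that a node $s$ \df{avoids} $F$ if neither $s$ nor any of its extensions belongs to $F$. Only finitely many nodes fail to avoid a given finite $F$.

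\begin{lemma}
\label{l:tree}
Let $m \in \N$ and let $F$ be a finite set of non-terminal nodes. Let $A$ be a set of pairwise incomparable nodes that avoid $F$ and have height at least $m+1$. Suppose that $g \in G_T$ is constant on the terminal nodes extending $s$, for each $s \in A$, and equals $1$ at all other terminal nodes. Then $g \in \cl_m(K_F)$.
\end{lemma}
\begin{proof}
Observe first that if $t$ properly extends some $s \in A$, then $\gamma[t] \in K_F$ for every $\gamma$. Indeed, the parent of any node where $\gamma[t]$ is non-trivial is $s$ or an extension of $s$, so it is not in $F$.

We argue by induction on $m$, for all $F$ and $A$ at once. Let $m = 0$. Every terminal node $t$ with $g(t) \neq 1$ properly extends a member of $A$. As $g$ is the limit in $X_T$ of finite products of the corresponding elements $g(t)[t]$, it lies in $\cl_0(K_F)$.

Now let $m \geq 1$, and let $F'$ be any finite set of non-terminal nodes. Let $A'$ be the set of those children of members of $A$ that avoid $F'$, and let $t_1, \ldots, t_n$ be the remaining children. Let $\gamma_i$ be the value of $g$ on the terminal nodes extending $t_i$, and put $k = \gamma_1[t_1] \cdots \gamma_n[t_n] \in K_F$. Then $k^{-1}g$ satisfies the hypotheses for $m-1$, $F'$, and $A'$. Hence $g \in K_F \cl_{m-1}(K_{F'})$. As the groups $K_{F'}$ form a neighborhood basis at $1$, we conclude that $g \in \cl_m(K_F)$.
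\end{proof}

\begin{lemma}
\label{l:word}
Suppose that the node $(n)$ has height at least $m+1$ for all large $n$, and let $w$ be a word in $r$ variables that is not a law of $\Gamma$. Then for every open normal subgroup $K$ of $G_T$, there is $\bar g \in \cl_m(K)^r$ with $w(\bar g) \notin K_{\{\emptyset\}}$.
\end{lemma}
\begin{proof}
Choose $\gamma_1, \ldots, \gamma_r \in \Gamma$ with $w(\bar\gamma) \neq 1$ and choose $F$ with $K_F \sub K$. For large $n$, the node $t = (n)$ avoids $F$ and has height at least $m+1$. By Lemma~\ref{l:tree} with $A = \{t\}$, the elements $g_j = \gamma_j[t]$ belong to $\cl_m(K)$. The value of $w(\bar g)$ at $t$, a child of the root, is $w(\bar\gamma) \neq 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:intro:main}]
Let
\begin{equation*}
T = \{\emptyset\} \cup \{(n) \cat s : n \in \N,\ s \in \N^{\leq n}\},
\end{equation*}
so that the node $(n)$ has height $n$. Let $E_\Gamma$ be the orbit equivalence relation of the translation action of $G_T$ on $X_T$.

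(i) $\Rightarrow$ (ii). If $\Gamma \in \fV$, then $G_T \in \fV$.

(ii) $\Rightarrow$ (iii). Borel maps are Baire measurable.

(iii) $\Rightarrow$ (i). Let $H \in \fV$ be as in (iii). If $\Gamma \notin \fV$, then some law $w$ of $\fV$, say of length $\ell$, fails in $\Gamma$. It is a law of $H$, so Lemma~\ref{l:word} with $m = \ell$ contradicts Theorem~\ref{th:criterion} with $N = K_{\{\emptyset\}}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:intro:varieties}]
In (i), one direction is trivial. If $\fU \not\sub \fV$, then there is a finitely generated group $\Gamma \in \fU \setminus \fV$, and $E_\Gamma$ is classifiable by a Polish group in $\fU$ but by none in $\fV$. For (ii), let $\Gamma$ be the quaternion group of order $8$; then $G_T$ is nilpotent of class $2$. For (iii), let $\Gamma$ be the free group on two generators, which satisfies no non-trivial law.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:intro:tsi}]
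Let $T = \N^{\leq 2}$. Then $X_T = \Gamma^{\N \times \N}$ and the orbit equivalence relation of $G_T$ is $F_\Gamma$. If $\Gamma \in \fV$, then $G_T$ is a TSI Polish group in $\fV$. If $\Gamma \notin \fV$, take a law of $\fV$ that fails in $\Gamma$. Every node $(n)$ has height $1$, so Lemma~\ref{l:word} with $m = 0$ and Theorem~\ref{th:criterion-tsi} show that no TSI Polish group in $\fV$ classifies $F_\Gamma$.
\end{proof}

\begin{remark}
\label{rem:height}
The tree in the last proof cannot be made shorter. For $T = \N^{\leq 1}$, the group $G_T$ is countable, and by Proposition~\ref{p:small-closures}, its orbit equivalence relation is classifiable by an abelian Polish group whatever $\Gamma$ is. In Theorem~\ref{th:intro:main}, nodes of unbounded height are used only to treat all laws at once. For a single law of length $\ell$, the same proof works with $T = \N^{\leq \ell + 2}$.
\end{remark}

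\begin{thebibliography}{KMPZ}

\bibitem[Ab\'e05]{Abe05}
M.~Ab\'ert, \emph{Group laws and free subgroups in topological groups}, Bull. London Math. Soc. \textbf{37} (2005), 525--534.

\bibitem[All23]{All23}
S.~Allison, \emph{Countable Borel treeable equivalence relations are classifiable by $\ell_1$}, preprint, 2023.

\bibitem[AP21]{AP21}
S.~Allison and A.~Panagiotopoulos, \emph{Dynamical obstructions to classification by (co)homology and other TSI-group invariants}, Trans. Amer. Math. Soc. \textbf{374} (2021), 8793--8811.

\bibitem[BK96]{BK96}
H.~Becker and A.~S.~Kechris, \emph{The descriptive set theory of Polish group actions}, London Math. Soc. Lecture Note Ser., vol.~232, Cambridge University Press, 1996.

\bibitem[DG17]{DG17}
L.~Ding and S.~Gao, \emph{Non-archimedean abelian Polish groups and their actions}, Adv. Math. \textbf{307} (2017), 312--343.

\bibitem[FS06]{FaS06}
I.~Farah and S.~Solecki, \emph{Borel subgroups of Polish groups}, Adv. Math. \textbf{199} (2006), 499--541.

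\bibitem[FS89]{FS89}
H.~Friedman and L.~Stanley, \emph{A Borel reducibility theory for classes of countable structures}, J. Symbolic Logic \textbf{54} (1989), 894--914.

\bibitem[GJ15]{GJ15}
S.~Gao and S.~Jackson, \emph{Countable abelian group actions and hyperfinite equivalence relations}, Invent. Math. \textbf{201} (2015), 309--383.

\bibitem[HMT21]{HMT}
A.~Hallb\"ack, M.~Malicki, and T.~Tsankov, \emph{Continuous logic and Borel equivalence relations}, arXiv preprint, September 2021.

\bibitem[Hjo99]{Hjo99}
G.~Hjorth, \emph{Orbit cardinals: on the effective cardinalities arising as quotient spaces of the form $X/G$ where $G$ acts on a Polish space $X$}, Israel J. Math. \textbf{111} (1999), 221--261.

\bibitem[Hjo00]{Hjo00}
G.~Hjorth, \emph{Classification and orbit equivalence relations}, Math. Surveys Monogr., vol.~75, Amer. Math. Soc., 2000.

\bibitem[Hjo06]{Hjo06}
G.~Hjorth, \emph{Subgroups of abelian Polish groups}, Set theory, Trends Math., Birkh\"auser, 2006, pp.~297--308.

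\bibitem[Kec92]{Kec92}
A.~S.~Kechris, \emph{Countable sections for locally compact group actions}, Ergodic Theory Dynam. Systems \textbf{12} (1992), 283--295.

\bibitem[KMPZ]{KMPZ}
A.~S.~Kechris, M.~Malicki, A.~Panagiotopoulos, and J.~Zielinski, \emph{On Polish groups admitting non-essentially countable actions}, Ergodic Theory Dynam. Systems, doi:10.1017/etds.2020.133; arXiv:1909.08110.

\bibitem[KST99]{KST99}
A.~S.~Kechris, S.~Solecki, and S.~Todorcevic, \emph{Borel chromatic numbers}, Adv. Math. \textbf{141} (1999), 1--44.

\bibitem[Lup22]{Lup22}
M.~Lupini, \emph{Complexity classes of Polishable subgroups}, preprint, 2022.

\bibitem[LP18]{LP18}
M.~Lupini and A.~Panagiotopoulos, \emph{Games orbits play and obstructions to Borel reducibility}, Groups Geom. Dyn. \textbf{12} (2018), 1461--1483.

\bibitem[Sol99]{Sol99}
S.~Solecki, \emph{Polish group topologies}, Sets and proofs, London Math. Soc. Lecture Note Ser., vol.~258, Cambridge University Press, 1999, pp.~339--364.

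\bibitem[Sol00]{Sol00}
S.~Solecki, \emph{Actions of non-compact and non-locally compact Polish groups}, J. Symbolic Logic \textbf{65} (2000), 1881--1894.

\end{thebibliography}

\end{document}
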